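# Optimal regularity in the Weyl problem with nonnegative curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ metric on $S^2$, positively curved except at one point, that has no $C^2$ isometric immersion in $\mathbb R^3$. Thus the $C^{1,1}$ embedding theorem of Guan–Li and Hong–Zuily is optimal for smooth metrics. In contrast, every real-analytic metric with $K\ge0$ has a $C^{2,\alpha}$ embedding. If $K$ vanishes to order at most $2m$ along geodesics, $m\ge2$, the embedding is $C^{2,1/m}$, and this exponent is sharp.

## 1. Introduction

Let $g$ be a smooth metric on $S^2$ with Gauss curvature $K$. If $K>0$, then $g$ has a smooth isometric embedding in $\mathbb R^3$ (Nirenberg [N], Pogorelov [P]). If $K\ge0$, it has a convex isometric embedding $\iota_g$ of class $C^{1,1}$ (Guan–Li [GL], Hong–Zuily [HZ]). Guan and Li asked in 1994 whether, and under what conditions on the smooth metric, the embedding is $C^{2,\alpha}$ or even $C^{2,1}$.

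The best previous results known to us are these.

* There are analytic metrics with $K\geq 0$ and no $C^3$ embedding (Iaia [I]; see also [BS]). Iaia's embeddings are $C^{2,1}$.
* There are metrics with $K\ge0$ and no $C^2$ embedding (Pogorelov, Nadirashvili–Yuan [NY]), but these metrics are only $C^{2,1}$.
* The embedding is smooth near a zero at which $K\approx|z|^{2m}$, provided its mean curvature has a positive lower bound (Guan [G], Guan–Sawyer [GS]). Jiang [J] obtained $C^{2,1}$ under another extrinsic hypothesis.
* Daskalopoulos and Savin [DS] proved $C^{2,\delta}$ regularity for $\det D^2u=|z|^\beta$, $\beta>0$. Building on this, Li and Su [LS] proved that $\iota_g\in C^{2,1}$ if $\operatorname{Hess}K$ is positive definite at every zero of $K$.

We show that the answer for general smooth metrics is negative, already at the level of $C^2$.

**Theorem 1.** *There is a $C^\infty$ metric on $S^2$, with $K>0$ except at one point, that admits no $C^2$ isometric immersion in $\mathbb R^3$. At the zero of $K$, the Hessian of $K$ has rank one.*

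In this example $K$ vanishes to infinite order along one geodesic. Say that $g$ has *type at most $2m$* if the restriction of $K$ to every geodesic has only zeros of order at most $2m$. This condition is intrinsic, and it allows $K$ to vanish on curves.

**Theorem 2.** *Let $g$ be a smooth metric on $S^2$ with $K\ge0$.*

*(a) If $g$ has type at most $2m$, $m\ge2$, then $\iota_g\in C^{2,1/m}$. The estimate is uniform on $C^\infty$-compact sets of such metrics.*

*(b) If $g$ is real-analytic, then $\iota_g\in C^{2,\alpha}$ for some $\alpha>0$.*

**Theorem 3.** *For every $m\ge2$ there is a real-analytic metric of type at most $2m$, with $K>0$ except at one point, that has no $C^{2,\gamma}$ isometric immersion in $\mathbb R^3$ for any $\gamma>1/m$.*

The theorem of Li and Su is the case $m=1$ of this scale. Part (b) makes no assumption on the zero set of $K$, and by Theorem 3 it has no universal exponent.

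**Methods.** For Theorem 1 we join two explicit surfaces by a path of metrics. If all the embeddings along the path were $C^2$, one normal curvature at the degenerate point would be positive on an open and closed set of parameters. But it is positive at one end and zero at the other. The main tool is a two-point maximum principle in the spirit of [Ko].

For Theorem 2 we use Caffarelli's theory of sections [C] and a dyadic comparison as in [JW]. The one-variable model equation, its partial Legendre transform, and the cutoff in Lemma 7 are ideas from [DS].

## 2. Standard facts

We work with $C^\infty$-compact families of metrics with $K\ge0$. Positive constants $c,C$ are uniform over the family, and $A\approx B$ means $cB\le A\le CB$.

**Embeddings.** The $C^{1,1}$ bound of [GL, HZ] is uniform over such a family. Convex realizations are unique up to Euclidean isometries [P]. A $C^2$ isometric immersion has total absolute curvature $4\pi$, so it is a convex embedding [CL, Ku] and is congruent to $\iota_g$.

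On $\{K>0\}$ the embedding is smooth, with uniform interior estimates where $K\ge c$ [N, P]. By compactness and uniqueness, once its position is normalized, $\iota_g$ depends continuously on $g$ in $C^1(S^2)$ and in $C^\infty_{\rm loc}(\{K>0\})$.

Over a disc of uniform radius in any tangent plane, the surface is the graph of a convex function $u(z)$, $z=(x,y)$, with
$$|Du|\le\tfrac12,\qquad 0\le D^2u\le\Lambda,\qquad \det D^2u=F:=K(1+|Du|^2)^2. \tag{1}$$
Graph coordinates are $C^{1,1}$. So in these coordinates $K$ is $C^{1,1}$, and $\sqrt K$ and $\sqrt F$ are Lipschitz. By the Gauss formula, $\iota_g$ is $C^2$ or $C^{2,\alpha}$ exactly when the graph functions are.

**Monge–Ampère estimates** (see [F]). A *section* is a nonempty set $S=\{u<\ell\}$, with $\ell$ affine, compactly contained in the chart. Its *depth* is $\max(\ell-u)$, and we put $\bar F=\sup_SF$. For $z\in S$, let $\delta_S(z)$ be the minimum, over supporting lines $L$ of $S$, of $\operatorname{dist}(z,L)$ divided by the width of $S$ perpendicular to $L$. Aleksandrov's maximum principle, after an affine normalization, gives
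$$(\ell-u)(z)^2\le C\,\delta_S(z)\,|S|^2\bar F. \tag{2}$$
Conversely, if $0\le\ell-u\le h$ and $F\ge\lambda$ on a convex set $T$, comparison with a quadratic on the John ellipse of $T$ gives
$$h\ge c\,|T|\sqrt\lambda. \tag{3}$$

We also use the two-dimensional interior estimate. If $U$ is convex and bounded, and $\det D^2U\approx1$ has bounded Lipschitz norm, then $c\le D^2U\le C$ on compact subsets.

## 3. A path of metrics

Let $k\ge0$ range over a compact subset of $C^\infty(\mathbb R)$, with $k(0)=0$. Put
$$u^0=\tfrac12x^2(1+y^2)+\int_0^y(y-t)k(t)\,dt,\qquad u^1=\tfrac12y^2+\tfrac1{12}x^4+\tfrac12x^2k(y).$$
Then
$$\det D^2u^0=(1-3y^2)x^2+(1+y^2)k,$$
$$\det D^2u^1=(1+\tfrac12x^2k''-k'^2)x^2+(1+\tfrac12x^2k'')k.$$
On a small disc $B_{2R}$, both functions are convex and both determinants are $\approx x^2+k(y)$.

Let $\omega$ be smooth on $[0,2R)$ and zero on $[0,R]$, with $\omega''>0$ on $(R,2R)$ and $\omega\to\infty$ at $2R$. The equation
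$$u^i(x,y)-x_3+\omega(|(x,y,x_3)|)=0$$
defines a smooth closed convex surface $\Sigma^i$, symmetric in $x$. Inside the ball of radius $R$ it is the graph of $u^i$. Outside that ball the defining function has positive definite Hessian, so $K>0$.

Fix three points on a great circle $\Gamma\subset S^2$, the first called $o$. Fix three rays from $(0,0,R/2)$ in the plane $x=0$, the first passing through the origin. Parametrize $\Sigma^i$ by the orientation-preserving conformal map from $S^2$ that sends the three points to the three rays. The symmetry in $x$ becomes an anticonformal map fixing three points of $\Gamma$, so it is the reflection in $\Gamma$. The resulting metrics $e^{2f_i}g_{S^2}$ depend continuously on $k$ in $C^\infty$, by continuity of normalized uniformization [ES].

Define
$$g_\tau=e^{2f_\tau}g_{S^2},\qquad f_\tau=(1-\tau)f_0+\tau f_1,\qquad 0\le\tau\le1 .$$
The quantity $e^{2f_\tau}K_\tau=1-\Delta f_\tau$ is affine in $\tau$. So these metrics form a compact family with $K\ge0$. If $k(y)>0$ for $0<|y|<2R$, then $K_\tau$ vanishes only at $o$.

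Let $u=u_\tau$ be the graph function of $\iota_{g_\tau}$ at $o$, with the $y$-axis tangent to $\Gamma$ and oriented as in the models. Thus $u(0)=0$ and $Du(0)=0$. By uniqueness, $u$ is even in $x$, and near the origin $u_0=u^0$ and $u_1=u^1$.

The $x$-coordinate of $\Sigma^i$ is a $C^{1,1}$ function of $z$ that vanishes simply on $x=0$. Hence, on a uniform square $Q=[-r,r]^2$,
$$F=\alpha x^2+\beta_0k(y_0)+\beta_1k(y_1). \tag{4}$$
Here $y_i$ is the $y$-coordinate of $\Sigma^i$, the functions $\alpha,\beta_i,y_i$ are uniformly Lipschitz, and
$$\alpha\approx1,\qquad \beta_i\ge0,\qquad \beta_0+\beta_1\approx1,\qquad y_i(0,y)/y\approx1.$$
Since $K$ is $C^{1,1}$ and even in $x$, we also have
$$cx^2\le F(x,y)\le C\big(x^2+F(0,y)\big),\qquad u_{xx}\ge F/\Lambda\ge cx^2. \tag{5}$$

## 4. Proof of Theorem 1

Take $k=k_++k_-$, defined as follows.

* The function $k_+$ is fixed, smooth and nondecreasing. It is zero on $(-\infty,0]$ and positive on $(0,\infty)$. It is constant on each of a sequence of disjoint intervals $[t_n/n,\,nt_n]$ tending to $0$.
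* The function $k_-$ is $\sum_{i\ge0}\epsilon_i\chi_i$ with $0\le\epsilon_i\le1$. Here $\chi_i\ge0$ is smooth, is positive exactly on $(-2^{1-i},-2^{-1-i})$, and satisfies $\|\chi_i\|_{C^i}\le2^{-i}$.

These functions $k$ form a compact family, and each vanishes to infinite order at $0$. All constants in this section are independent of $(\epsilon_i)$ and $\tau$. The $\epsilon_i$ will be chosen last.

For $W>0$ set
$$\Theta(y,W)=\max_{0\le x_1\le x_2\le r}\int_{x_1}^{x_2}\Big(\frac xW-u_x(x,y)\Big)dx .$$
This is nonnegative and nonincreasing in $W$. It vanishes exactly when $u_x(x,y)\ge x/W$ for all $x\in[0,r]$. By (5), there is $W_*$ such that $u_x(r,y)>r/W_*$ for $|y|\le r$.

**Lemma 4.** *There is $c_0>0$ with the following property. Suppose $u\in C^2$, $0<\eta\le\sigma\le r$, and $W_*\le W\le M\le c_0/\sigma$. Then*
$$\Theta(y,\,W+2M\eta/\sigma)\le\max\{\Theta(\eta,W),\,\Theta(-\sigma,M)\}\qquad(0\le y\le\eta).$$

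*Proof.* On $[-\sigma,\eta]$ put $B(y)=W+M(2t-t^2/2)$, where $t=(\eta-y)/\sigma\in[0,2]$. Then
$$B(\eta)=W,\quad B(-\sigma)\ge M,\quad W\le B\le3M,\quad |B'|\le2M/\sigma,\quad B''=-M/\sigma^2 .$$
Also $B\le W+2M\eta/\sigma$ on $[0,\eta]$.

Let $\phi=u-x^2/(2B)$. Maximize $\phi(x_1,y)-\phi(x_2,y)$ over $0\le x_1\le x_2\le r$ and $-\sigma\le y\le\eta$. If the lemma fails, the maximum is positive and is attained with $-\sigma<y<\eta$. Then $x_1<x_2$. Also $x_2<r$, because $\phi_x(r,y)>0$. Since $\phi$ is even in $x$, this is an unconstrained local maximum even if $x_1=0$.

Write $z_i=(x_i,y)$. At the maximum,
$$u_{xx}(z_1)\le\frac1B\le u_{xx}(z_2),\qquad u_y(z_2)-u_y(z_1)=-\frac{B'}{2B^2}(x_2^2-x_1^2), \tag{6}$$
and $D^2\phi(z_1)[e_1,e_1]\le D^2\phi(z_2)[e_2,e_2]$ for all vectors $e_i=(s_i,1)$. For $e=(s,1)$ we have
$$D^2\Big(\frac{x^2}{2B}\Big)[e,e]=\frac1B\Big(s-\frac{xB'}B\Big)^2-\frac{B''x^2}{2B^2}.$$

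At $z_1$ choose $s_1=x_1B'/B$, and use $u_{xx}\,D^2u[e_1,e_1]\ge F$. At $z_2$ choose $s_2=-u_{xy}/u_{xx}$, so that $D^2u[e_2,e_2]=F/u_{xx}$. With (6) this gives
$$BF(z_1)+\frac{B''x_1^2}{2B^2}\le BF(z_2)+\frac{B''x_2^2}{2B^2}.$$

By evenness, the $x$-derivatives of $K$ and of $u_x^2$ are $O(x)$. So (1) and the identity in (6) give
$$F(z_2)-F(z_1)\le C(1+|B'|/B^2)(x_2^2-x_1^2).$$
Therefore $-B''\le C(B^3+B|B'|)$. This implies $1\le C(c_0^2+c_0)$, which is false for small $c_0$. ∎

**Lemma 5 (a gap).** *The numbers $\epsilon_i>0$ can be chosen so that, for every $\tau$, if $u\in C^2$ and $u_{xx}(0)>0$, then $u(x,0)\ge cx^2$ on $[0,r]$.*

*Proof.* Assume $u\in C^2$ and $u_{xx}(0)>0$. Put $\varphi(t)=u(0,-t)$. Near the origin $u_{yy}(0,y)=F(0,y)/u_{xx}(0,y)$, so $\varphi$ vanishes to infinite order at $0$.

**Step 1: doubling.** We claim that there are uniform $\rho_0\in(0,r)$ and $\theta\in(3/4,1)$ such that, for $t\le\rho_0$,
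$$\varphi(t)>0\ \text{ and }\ \sup_{[-t,0]}F(0,\cdot)\le\varphi(t)\quad\Longrightarrow\quad\varphi(\theta t)\ge\tfrac12\varphi(t). \tag{7}$$

Let $h=\varphi(t)$ and $\ell=-hy/t$. The set $S=\{u<\ell\}$ is symmetric in $x$, projects onto $-t<y<0$, and has depth at most $h$. By (5), it is compactly contained in $Q$ when $\rho_0$ is small. Let $a=\sup_S|x|$.

The closure of $S$ contains a triangle with vertices $(0,0)$, $(0,-t)$ and $(a,y_*)$. Applying (3) to its part in $\{x\ge a/2\}$ gives $h\ge ca^2t$.

Suppose $\varphi(\theta t)<h/2$. Then $\ell-u\ge h/4$ at $(0,-\theta t)$. Since $u_{xx}\le\Lambda$, we get $a^2\ge ch$, and so $\bar F\le Ca^2$ by (5). Now (2) yields
$$h^2\le C(1-\theta)a^4t^2\le C(1-\theta)h^2.$$
This is impossible for $\theta$ near $1$, which proves (7).

**Step 2: estimates on the negative side.** Put $\rho_j=\theta^j\rho_0$. Let $\delta_j>0$ be numbers to be chosen, with $\delta_{j+1}\le\delta_j/2$, and assume that
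$$F(0,y)\le\delta_j\quad\text{for }-\rho_j\le y\le0,\ j\ge0. \tag{8}$$
If $\varphi(\rho_j)\ge\delta_j$, then (7) gives inductively $\varphi(\rho_i)\ge2^{j-i}\delta_j$ for all $i\ge j$. This contradicts vanishing to infinite order. Hence $\varphi(\rho_j)<\delta_j$ for every $j$.

For $(x,y)\in Q$ with $x>0$, consider the triangle with vertices $(0,0)$, $(0,-\rho_j)$ and $(x,y)$. On it, $0\le u\le u(x,y)+\delta_j$. Using (3) as before, we obtain
$$u(x,y)\ge c_1\rho_jx^2-\delta_j\quad\text{on }Q. \tag{9}$$

Let $-\rho_j\le y\le0$ and $M\ge2/(c_1\rho_j)$. By convexity,
$$xu_x\ge u(x,y)-u(0,y)\ge2x^2/M-2\delta_j.$$
So $u_x\ge x/M$ when $x\ge\sqrt{2M\delta_j}$. Since $u_x\ge0$ for all $x\ge0$, it follows that
$$\Theta(y,M)\le\delta_j\qquad\big(-\rho_j\le y\le0,\ \ M\ge2/(c_1\rho_j)\big). \tag{10}$$

**Step 3: a starting line on the positive side.** Let $\eta=t_n$, $\bar k=k_+(\eta)$ and $h=\eta^2\bar k$. We claim that there is $W_0\ge W_*$, independent of $n$, such that
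$$\Theta(\eta,W_0)=0\quad\text{if $n$ is large and }\delta_0\le h. \tag{11}$$

First we show that $h':=u(0,2\eta)\le Ch$. We may assume $h'>h$. Let $\ell(y)$ be the affine function agreeing with $u(0,y)$ at $y=\pm2\eta$. Since $u(0,-2\eta)\le\delta_0$, the section $\{u<\ell\}$ lies in $\{|y|<2\eta,\ u<h'\}$. On it, (9) gives $x^2\le Ch'$, and (4), (5), (8) give $F\le C(h'+\bar k)$. As $\ell(0)\ge h'/2$, estimate (2) yields
$$h'^2\le Ch'\eta^2(h'+\bar k).$$
For small $\eta$ this implies $h'\le Ch$.

By (9) and convexity, we now have $u_x(x,\eta)\ge cx$ for $x\ge R_1\sqrt h$, with a uniform $R_1$.

For smaller $x$, consider $U(X,Y)=u(\sqrt hX,\eta Y)/h$ on the box $|X|\le2R_1$, $\frac12\le Y\le2$. It is uniformly bounded. For large $n$, both $y_0$ and $y_1$ lie in $[t_n/n,nt_n]$ throughout the box, because $\sqrt h=o(\eta)$. So (4) gives
$$\det D^2U=F/\bar k=\alpha\eta^2X^2+\beta_0+\beta_1.$$
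This is $\approx1$ and uniformly Lipschitz. The interior estimate gives $U_{XX}(X,1)\ge c$ for $|X|\le R_1$. Since $u_x(0,\eta)=0$, claim (11) follows.

**Step 4: iteration.** Define
$$M_j=\frac2{c_1\rho_j}+W_0+4,\qquad \sigma_j=\min\Big\{\rho_j,\frac{c_0}{M_j}\Big\},\qquad W_{j+1}=W_j+2^{1-j}.$$
Then $W_j\le W_0+4\le M_j$. Choose a decreasing sequence $\eta_j>0$ with $2M_j\eta_j/\sigma_j\le2^{-j}$, where $\eta_0=t_n$ is as in Step 3.

On the segment $y=\eta_{j+1}$ of $Q$, formula (4) bounds $K$ below by a positive constant independent of $(\epsilon_i)$ and $\tau$. So $u$ has a $C^3$ bound there depending only on $j$, and $u_x/x$ has such a Lipschitz bound.

If $u_x/x<1/W_{j+1}$ somewhere on this segment, then $u_x/x$ lies a definite amount below $1/(W_j+2^{-j})$ on an interval of definite length. Hence there is $\delta_j^*>0$, independent of $(\epsilon_i)$ and $\tau$, such that
$$\Theta(\eta_{j+1},W_j+2^{-j})\le\delta_j^*\quad\Longrightarrow\quad\Theta(\eta_{j+1},W_{j+1})=0. \tag{12}$$

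Now fix $\delta_j\le\delta_j^*$ with $\delta_0\le\eta_0^2k_+(\eta_0)$ and $\delta_{j+1}\le\delta_j/2$. By (4), we have $F(0,y)\le C\sup_{[-C|y|,0]}k_-$ for $y\le0$. The support of each $\chi_i$ meets only finitely many of the intervals $[-C\rho_j,0]$. So we can choose all $\epsilon_i>0$ small enough that (8) holds for every $\tau$.

By (11), $\Theta(\eta_0,W_0)=0$. If $\Theta(\eta_j,W_j)=0$, then Lemma 4 and (10) give
$$\Theta(y,W_j+2^{-j})\le\delta_j\qquad(0\le y\le\eta_j),$$
and (12) continues the induction. In particular $\Theta(0,W_0+4)\le\delta_j$ for all $j$. Therefore $u_x(x,0)\ge x/(W_0+4)$ on $[0,r]$. ∎

**End of the proof of Theorem 1.** Fix $k$ as in Lemma 5. Each $K_\tau$ vanishes only at $o$, where by (4) its Hessian has rank one. Suppose that every $\iota_{g_\tau}$ is $C^2$, and let
$$T=\{\tau\in[0,1]:(u_\tau)_{xx}(0)>0\}.$$
The explicit models show that $0\in T$ and $1\notin T$. By Lemma 5 and uniform convergence, $T$ is closed.

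To see that $T$ is open, let $\tau_0\in T$. By (5), the continuous function $(u_{\tau_0})_{xx}$ is positive on $[0,r]\times\{0\}$. Choose $M\ge W_*$, and then $\sigma\le\min\{r,c_0/M\}$, so that it is at least $2/M$ on $[0,r]\times[-\sigma,\sigma]$.

The curvature is positive on the lines $y=\pm\sigma$, so $u_\tau\to u_{\tau_0}$ in $C^2$ there as $\tau\to\tau_0$. Thus $\Theta(\pm\sigma,M)=0$ for $\tau$ near $\tau_0$. Lemma 4 with $\eta=\sigma$ and $W=M$ gives $\Theta(0,3M)=0$, so $\tau\in T$.

This contradicts the connectedness of $[0,1]$. Hence some $\iota_{g_\tau}$ is not $C^2$, and by Section 2 this $g_\tau$ has no $C^2$ isometric immersion. ∎

## 5. Proof of Theorem 2

### 5.1. Approximation

Let $K_{\rm av}>0$ be the mean of $K$, and solve $\Delta_g\psi=K-K_{\rm av}$. For $0<t\le1$, the metric $e^{2t\psi}g$ has curvature $e^{-2t\psi}((1-t)K+tK_{\rm av})>0$.

We claim that there are $N$ and $C$ such that, for all small $t\ge0$, the restriction $\kappa$ of the curvature to any unit-speed geodesic satisfies
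$$|\kappa^{(N+1)}|\le C\sum_{j\le N}|\kappa^{(j)}|. \tag{13}$$

In case (a), take $N=2m$. The sum is then bounded below by compactness, uniformly when $g$ ranges over a compact set.

In case (b), $\psi$ is analytic. Regard the curvature $K$ and the geodesic vector field $G$ as analytic objects on the manifold of pairs $(t,\text{unit vector})$. The ring of analytic germs is Noetherian, so near each point $G^{N+1}K=\sum_{j\le N}c_jG^jK$ for some $N$ and analytic $c_j$. Applying $G$ gives such a relation for every larger $N$. Compactness now gives (13).

It suffices to prove uniform Hölder estimates for $D^2u$ when $t>0$. Unless stated otherwise, we therefore assume that $u$ is smooth and $F>0$. All sections below lie well inside their chart.

### 5.2. Geometry of sections

**Lemma 6.** *There is $d_0>0$ such that, on each section $S$ of diameter $d\le d_0$, some polynomial $\Pi$ of degree at most $N$ satisfies $|F-\Pi|\le Cd\bar F$. In case (a), also $\bar F\ge cd^{2m}$.*

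*Proof.* Let $T$ be the Taylor polynomial of $\kappa$ of degree $N$ at $0$. By (13), Gronwall's inequality, and equivalence of norms on polynomials, for small $L$ we have
$$\sup_{[0,L]}|\kappa-T|\le CL^{N+1}\sum_{j\le N}|\kappa^{(j)}(0)|\le CL\sup_{[0,L]}|T|\le CL\sup_{[0,L]}\kappa. \tag{14}$$
The last inequality follows from the first two by absorption.

Write $S=\{u<\ell_{z_0}+h\}$, where $\ell_{z_0}$ is the tangent plane at $z_0$. Given $z\in S$, let $\gamma:[0,L]\to\mathbb R^3$ be the minimizing geodesic from the point over $z_0$ to the point over $z$. Then $L\le Cd$.

Since $\gamma''$ is a nonnegative multiple of the inner normal, the function $q=u-\ell_{z_0}$ along $\gamma$ satisfies $q''\ge\frac12|\gamma''|$. Also $q(0)=q'(0)=0$ and $q(L)<h$. Hence $\gamma$ stays over $S$, and
$$|\gamma(L)-\gamma(0)-L\gamma'(0)|\le2h.$$
Taking $z$ far from $z_0$ and using (14) proves the last assertion of the lemma.

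Let $v=L\gamma'(0)$, and let $v'$ be the tangent vector at $\gamma(0)$ that projects to $z-z_0$. By the last display and (2),
$$|v-v'|\le Ch\le Cd^2\bar F^{1/2}.$$
Since $\sqrt K$ is Lipschitz, it follows that $K(\exp sv')\le C\bar F$ for $0\le s\le1$, and that
$$|K(\exp v)-K(\exp v')|\le Cd^2\bar F.$$
By (14), $K(\exp v')$ is within $Cd\bar F$ of the degree $N$ Taylor polynomial of $K\circ\exp$ evaluated at $v'$. This is a polynomial in $z$. Finally, $(1+|Du|^2)^2$ varies by $O(d)$ on $S$. ∎

Decrease $d_0$ if necessary. By Lemma 6 and Markov's inequality for polynomials, $F\ge\bar F/2$ on a copy of $S$ contracted by a fixed factor towards a maximum point of $F$. So (2) and (3) give, for a section of depth $h$ and diameter at most $d_0$,
$$h\approx|S|\bar F^{1/2},\qquad(\ell-u)(z)\le C\delta_S(z)^{1/2}h. \tag{15}$$
These inequalities pass to the limit $t=0$.

They imply, by Caffarelli's argument, that the limit surface is strictly convex. Suppose it has a face $E$ with more than one point. Take an exposed point of $E$ as origin, with $E\setminus\{0\}\subset\{y<0\}$, and fix a small $\rho>0$. As $s\downarrow0$, the sections $S=\{u<s(y+\rho)\}$ shrink to $E\cap\{y>-\rho\}$, which has small diameter. Then $\delta_S(0)\to0$, while $(\ell-u)(0)/h\to1$. This contradicts (15).

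By compactness there is therefore $h_0>0$ such that all sections
$$S_h(z_0)=\{u<\ell_{z_0}+h\},\qquad h\le h_0,$$
have diameter at most $d_0$. By (15), $\delta_{S_h}\ge c$ on $S_{h/2}$. Together with convexity, this gives a uniform $\vartheta<1$ such that
$$\tfrac12(S_h-z_0)\subset S_{h/2}-z_0\subset\vartheta(S_h-z_0). \tag{16}$$
It also gives an ellipse $\mathcal E$ centred at $0$ with $\mathcal E\subset S_h-z_0\subset C\mathcal E$. Let $a\le b$ be its semiaxes, and set
$$H=h/a^2,\qquad\varepsilon=b/H.$$
Each of $a,b,H,\varepsilon$ changes by a bounded factor when $h$ is halved. By (1), $H\le C$, so $b\le C\varepsilon$.

Rotate coordinates so that $x$ is the short axis, and normalize:
$$U(X,Y)=h^{-1}(u-\ell_{z_0})(z_0+(aX,bY)),\qquad B_1\subset\Omega:=\{U<1\}\subset B_C .$$
Then $f:=\det D^2U=\varepsilon^2F/a^2$. From (15) and $|DF|\le C\sqrt F$ we get
$$\sup_\Omega f\approx1,\qquad a\approx\varepsilon\bar F^{1/2},\qquad|f_X|\le C\varepsilon\sqrt f. \tag{17}$$

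Suppose $\varepsilon\le1$. Restrict the normalized polynomial of Lemma 6 to a chord joining a lowest and a highest point of $\overline\Omega$, parametrized by $Y$, and add $C\varepsilon$. By (17), this gives a polynomial $\Pi(Y)$ of degree at most $N$ with
$$0<f\le\Pi(Y)\le f+C\varepsilon\quad\text{on }\overline\Omega. \tag{18}$$

### 5.3. Two auxiliary estimates

Given a positive function $f(p,Y)$, write
$$\mathcal L=\partial_Y^2+f\partial_p^2,\qquad\mathcal Dw=(\sqrt f\,w_p,\ w_Y).$$

**Lemma 7.** *Consider the box $|p|,|Y|\le\varrho$, where $\varrho\le1/10$. Suppose $0<f\le C_0$ and $|f-\Pi(Y)|\le\mu$, where $\Pi\ge0$ is a polynomial of degree at most $N$ with $\sup\Pi\ge1/C_0$. Let $w$ be smooth with $|w|\le C_0$, put $\xi=w_p$, and suppose*
$$|\mathcal Lw|\le\mu(1+|\mathcal Dw|),\qquad|\mathcal L\xi|\le\mu\big(|\mathcal D\xi|+(1+|\xi|)(1+|\mathcal Dw|)\big). \tag{19}$$
*If $\mu$ is small, then $|\xi|\le C$ on the half-size box. The constants depend only on $N,C_0,\varrho$.*

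*Proof.* Each of the intervals $\pm(\varrho/2,\varrho)$ contains a subinterval of definite length on which $\Pi\ge2c$, and hence $f\ge c$. Choose a cutoff $\zeta=\zeta_1(p)\zeta_2(Y)$, equal to $1$ on the half-size box, with $\zeta_2'$ supported in these subintervals. Then $|\mathcal D\zeta|^2+|\mathcal L\zeta|\le Cf$.

Put $\beta=1/(48C_0^2)$, and consider a maximum point of
$$\Psi=\log|\xi|+\log\zeta+\beta w^2+Y^2.$$
We may assume $|\xi|\ge1$ there. From $\mathcal D\Psi=0$ we get
$$|\mathcal D\xi|^2/\xi^2\le Cf/\zeta^2+12\beta^2C_0^2|\mathcal Dw|^2+12\varrho^2 .$$
By (19),
$$|\mathcal L\xi|/|\xi|\le|\mathcal D\xi|^2/\xi^2+C\mu(1+|\mathcal Dw|^2).$$
Hence
$$0\ge\mathcal L\Psi\ge(2\beta-24\beta^2C_0^2-C\mu)|\mathcal Dw|^2+(2-24\varrho^2-C\mu)-Cf/\zeta^2 .$$
For small $\mu$ this gives $\beta f\xi^2\le Cf/\zeta^2$. Thus $\zeta|\xi|\le C$ at the maximum point, and the lemma follows. ∎

We next recall the partial Legendre transform. If $\det D^2U=f$ and $U_{XX}>0$, take $(p,Y)=(U_X,Y)$ as coordinates. Then $X=X(p,Y)$ satisfies
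$$X_{YY}+(fX_p)_p=0,\qquad U_{XX}=1/X_p,\qquad U_{XY}=-X_Y/X_p. \tag{20}$$
Suppose $U$ is uniformly Lipschitz and has a uniform modulus of strict convexity in $X$ on a fixed ball. Comparing $U_X$ with horizontal difference quotients shows that these coordinates cover a box of definite size about the image of the centre.

**Lemma 8.** *Let $B_1\subset\Omega\subset B_C$ be convex. Let $\Pi(Y)$ be a polynomial of degree at most $N$, positive on $\overline\Omega$, with $\sup_\Omega\Pi\approx1$. Let $V$ be the convex solution of $\det D^2V=\Pi$ with $V=1$ on $\partial\Omega$. Then $\|V\|_{C^3(B_{1/2})}\le C$ and $V_{XX}\ge c$ on $B_{1/2}$, independently of $\inf\Pi$.*

*Proof.* The solution is smooth in $\Omega$. The density $\Pi$ is doubling on convex sets, with a constant depending only on $N$. So $V$ has a uniform modulus of strict convexity on $B_{3/4}$ [C]. Since $\Pi$ is independent of $X$, Pogorelov's estimate in the $X$ direction gives $V_{XX}\le C$ there (see [DS, §2]).

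In the coordinates (20), $X$ and all its $p$-derivatives solve $\mathcal Lw=0$ with $f=\Pi$. Repeated use of Lemma 7 bounds them on smaller boxes. The equation then bounds their second $Y$-derivatives, and interpolation bounds their first $Y$-derivatives. Thus $X$ is bounded in $C^2$ and $X_p\approx1$. The lemma follows from (20) and $V_{YY}=(\Pi+V_{XY}^2)/V_{XX}$. ∎

### 5.4. Sections with small $\varepsilon$

**Lemma 9.** *There is $\varepsilon_0>0$ such that, if $S_h(z_0)$ has $h\le h_0$ and $\varepsilon\le\varepsilon_0$, then $|D^2u(z_0)|\approx H$. Moreover, for each $\gamma\in(0,1)$,*
$$|D^2u(z)-D^2u(z_0)|\le C_\gamma H\big(|z-z_0|/a\big)^\gamma\qquad(|z-z_0|\le ca).$$

*Proof.* **Step 1: the centre.** Let $V$ be the solution in Lemma 8 for the polynomial in (18). The comparison principle and the superadditivity of $\det^{1/2}$ give
$$|U-V|\le C\varepsilon^{1/2}. \tag{21}$$
Let $v$ be the function obtained from $V$ by undoing the normalization. Then $|D^2v(z_0)|\approx H$.

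Make the same construction at the heights $2^{-j}h$, as long as $\varepsilon_j\le1$, and put $A_j=D^2v_j(z_0)$. Thus $|A_j|\approx H_j$. In the $j$-th normalization, $v_j$ and $v_{j+1}$ are bounded in $C^3$ on a fixed ball, by (16), and they differ there by at most $C\varepsilon_j^{1/2}$. Interpolating and scaling back gives
$$|A_{j+1}-A_j|\le C\varepsilon_j^{1/6}|A_j|. \tag{22}$$

As long as $|A_j|$ is within a factor $2$ of $|A_0|$, (16) gives $\varepsilon_j=b_j/H_j\le C\vartheta^j\varepsilon$. For small $\varepsilon_0$, summing (22) shows inductively that this holds for all $j$.

Furthermore $A_j\to D^2u(z_0)$. Indeed, $u$ is smooth with positive definite Hessian, so its normalizations stay bounded in $C^3$, and we can interpolate with (21). No uniformity is needed for this limit. Consequently
$$|D^2u(z_0)-D^2v(z_0)|\le C\varepsilon^{1/6}H. \tag{23}$$

**Step 2: nearby points.** By (21), convexity, and the bound on $D^2V$, we have $|DU-DV|\le C\varepsilon^{1/4}$ on $B_{1/4}$. Since $DU(0)=0$, the gradient $DU$ is small on a small fixed ball $B_{c_2}$. For $z$ corresponding to a point of this ball,
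$$S_{h/4}(z_0)\subset S_{h/2}(z)\subset S_h(z_0).$$
So $S_{h/2}(z)$ has comparable parameters and a comparable normalization. Decrease $\varepsilon_0$ so that (23) applies to it, and compare its model with $v$ by the interpolation used for (22). We obtain $|D^2u(z)-D^2v(z)|\le C\varepsilon^{1/6}H$. By Lemma 8,
$$U_{XX}\approx1,\qquad|D^2u|\le CH\qquad\text{on }B_{c_2}. \tag{24}$$

**Step 3: a third derivative.** Use the coordinates (20) on a fixed box, and put $w=X_p\approx1$ and $\xi=w_p$. Differentiating (20) gives
$$-\mathcal Lw=3f_Xw\xi+f_{XX}w^3,$$
$$-\mathcal L\xi=4f_Xw\xi_p+3f_X\xi^2+6f_{XX}w^2\xi+f_{XXX}w^4. \tag{25}$$

The Christoffel symbols in graph coordinates are $u_{ij}u_l/(1+|Du|^2)$. The covariant derivatives of $K$ are bounded, and $|DK|\le C\sqrt F$. Hence $|D^2K|\le C$ and $|K_{xxx}|\le C(1+\sqrt F|u_{xxx}|)$. By (1),
$$|F_{xx}|\le C(1+F|Du_{xx}|),\qquad|F_{xxx}|\le C\big(1+\sqrt F\,|Du_{xx}|+F|Du_{xxx}|\big).$$

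We have $u_{xx}=H/w$, and
$$a\partial_x=w^{-1}\partial_p,\qquad a\partial_y=(u_{xy}/H)\,\partial_p+(a/b)\,\partial_Y.$$
These coefficients are bounded, by (24). Therefore
$$a\sqrt f\,|Du_{xx}|\le CH|\mathcal Dw|,\qquad a^2\sqrt f\,|Du_{xxx}|\le CH\big(|\mathcal D\xi|+|\xi||\mathcal Dw|\big).$$
Now use $f_{XX}=\varepsilon^2F_{xx}$, $f_{XXX}=\varepsilon^2aF_{xxx}$, $\varepsilon^2F=a^2f$ and $aH\le C\varepsilon$. We obtain
$$|f_{XX}|\le C\varepsilon(1+|\mathcal Dw|),\qquad|f_{XXX}|\le C\varepsilon\big(1+|\mathcal D\xi|+(1+|\xi|)|\mathcal Dw|\big).$$
Together with (17) and (25), these give (19) with $\mu=C\varepsilon$. By Lemma 7, $X_{pp}=\xi$ is bounded on a smaller box.

**Step 4: the Hölder bound.** By (20), $X_{YY}=-f\xi-f_Xw^2$ is also bounded. So $X$ has bounded Laplacian, and it is bounded in $C^{1,\gamma}$ on a smaller box. By (20), $U_{XX}$ and $U_{XY}$ are then bounded in $C^\gamma$ on a fixed ball about $0$. Since $u_{xx}=HU_{XX}$ and $u_{xy}=H(a/b)U_{XY}$, the lemma follows for these two entries.

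For $u_{yy}=(F+u_{xy}^2)/u_{xx}$, note that $\bar F^{1/2}\approx Ha/b\le H$ and $a\le H$. Hence
$$|F(z)-F(z_0)|\le CH|z-z_0|\le CH^2|z-z_0|/a,$$
and the estimate follows from (24). ∎

### 5.5. Conclusion

In case (a), put $\alpha=1/m$. In case (b), choose $\alpha\in(0,\frac12]$ with $\vartheta\le2^{-\alpha/2}$. Then (16) gives $b\le Ch^{\alpha/2}\le Ca^\alpha$ for every section with $h\le h_0$.

Take two points $z_0,z_1$, labelled so that $|D^2u(z_1)|\le|D^2u(z_0)|$. Let $j\ge0$ be the least integer for which $S_h(z_0)$, $h=2^{-j}h_0$, has $\varepsilon\le\varepsilon_0$. It exists because $D^2u(z_0)>0$. We claim that
$$H\le Ca^\alpha .$$
If $j=0$, then $a\ge c$ and the claim is clear. Otherwise $\varepsilon\approx1$, so $H\approx b$. This settles case (b). In case (a), (17) and Lemma 6 give $a\approx\bar F^{1/2}\ge cb^m$, which again proves the claim.

If $|z_1-z_0|\le ca$, Lemma 9 with $\gamma=\alpha$ gives
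$$|D^2u(z_1)-D^2u(z_0)|\le C|z_1-z_0|^\alpha .$$
If $|z_1-z_0|>ca$, the left side is at most $2|D^2u(z_0)|\le CH\le Ca^\alpha$, so the same bound holds. The estimate is uniform in $t$. Letting $t\to0$ proves Theorem 2. ∎

## 6. Proof of Theorem 3

Apply Section 3 with $k(y)=y^{2m}$. Approximate $f_0,f_1$ in $C^\infty$ by reflection-invariant analytic functions with the same $(2m+2)$-jets at $o$. To do so, approximate by polynomials, correct the jets, and symmetrize.

This changes $1-\Delta f_i$ by at most a small multiple of $\operatorname{dist}(\cdot,o)^{2m+1}$. So the new metrics, and the path $g_\tau$ joining them, are analytic and have $K>0$ off $o$. Near $o$,
$$F\approx x^2+y^{2m},\qquad F=(\alpha_0+o(1))x^2+O(y^{2m}),\quad\alpha_0>0. \tag{26}$$
The curvature vanishes to order $2m$ along the geodesic $\Gamma$, and to order $2$ along the other geodesics through $o$. Thus the type is at most $2m$.

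By Theorem 2(a) and uniqueness, $D^2u(0)$ depends continuously on these metrics. For close enough approximations, $u_{xx}(0)-u_{yy}(0)$ is therefore positive at $\tau=0$ and negative at $\tau=1$. Choose $\tau$ at which it vanishes. Since $u_{xy}(0)=0$ and $\det D^2u(0)=0$, we get $D^2u(0)=0$.

Suppose that this $u$ is $C^{2,\gamma}$, with $1/m<\gamma\le1$. Then $u\le C|z|^{2+\gamma}$. Define $a_1(h),a_2(h)>0$ by $u(a_1,0)=u(0,a_2)=h$. The section $S_h(0)$ is symmetric in $x$ and comparable to an ellipse centred at $0$. So it is comparable to the rectangle with half-sides $a_1,a_2$. By (15) and (26),
$$h\approx a_1a_2(a_1+a_2^m).$$
Since $h\le Ca_1^{2+\gamma}$, we get $a_2\le Ca_1^\gamma$, and hence $a_2^m=o(a_1)$ as $h\to0$.

The normalized function $U=h^{-1}u(ca_1X,ca_2Y)$ therefore satisfies
$$\det D^2U=c_hX^2+o(1),\qquad c_h\approx1.$$
Apply Lemma 8 with the variables interchanged, adding $o(1)$ to make the polynomial positive. We obtain $V$ with $|U-V|=o(1)$, and with $|D^2V|\le C$ and $V_{YY}\ge c$ on $B_{1/2}$. As $U\ge U(0)=0$, both $V(0)$ and $DV(0)$ tend to zero. Hence
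$$U(0,Y)\ge cY^2-o(1)\qquad(|Y|\le\tfrac12).$$

So for each fixed small $\lambda>0$ and all sufficiently small $h$,
$$a_2(\lambda h)\le C\sqrt\lambda\,a_2(h),$$
with $C$ independent of $\lambda$. Iteration gives $a_2(h)=O(h^\beta)$ for every $\beta<\frac12$. This contradicts $h\le Ca_2^{2+\gamma}$. By Section 2, $g_\tau$ has no $C^{2,\gamma}$ isometric immersion. ∎
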